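\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\gT}{\Theta}
\newcommand{\gth}{\theta}
\newcommand{\ot}{\otimes}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Lef}{Lef}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\ch}{ch}
\theoremstyle{plain}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{prp}[lma]{Proposition}
\newtheorem{cor}[lma]{Corollary}
\theoremstyle{definition}
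\newtheorem{prd}[lma]{Proposition-Definition}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{ntt}[lma]{Notation}
\newtheorem{dsc}[lma]{}

\begin{document}
\title[Jacobians and singularities of theta divisors]{Recognizing Jacobians in every genus from the singularities of their theta divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a complex principally polarized Abelian variety of dimension $g\geq4$ whose theta divisor is singular in dimension at least $g-4$ is a Jacobian or has a vanishing thetanull. This was conjectured by Beauville and Debarre, and was known for $g\leq5$. Consequently, away from the thetanull divisor, the condition of Andreotti and Mayer solves the Schottky problem in every genus.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The problem of telling Jacobians apart from other principally polarized Abelian varieties (ppavs) is as old as the work of Riemann and Schottky. One line of attack extracts from the theta divisor the equations of a canonical curve, and then asks whether this curve gives back the Abelian variety. Theta hyperplanes determine a generic curve \cite{CS}. They were turned into such equations by Lehavi in genera $4$ and $5$ (see \cite{L1}, \cite{L2}), and by \c{C}elik and Lehavi in genera $6$ and $7$ (see \cite{CL}), one genus at a time.

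Andreotti and Mayer \cite{AM} found a source of equations which works in all genera. The theta divisor of a Jacobian is singular in dimension at least $g-4$, and its tangent cones at double points are quadrics through the canonical curve. They proved that the closure of the Jacobian locus $J_g$ is an irreducible component of
\[
N_{g-4}=\{(A,\gT):\dim\Sing\gT\geq g-4\}.
\]
There are other components \cite{D1}. All the known ones lie in the divisor $\gth_{\rm null}$ of ppavs with a {\em vanishing thetanull}, i.e.\ with an even $2$-torsion point on a symmetric theta divisor. Beauville and Debarre conjectured that this is always the case (see \cite{GH}, Conjecture 3.15(1)). For $g=4,5$ this follows from the theory of Prym varieties (see \cite{B}, \cite{D2}, \cite{Do}).

Two neighboring problems were solved very recently. Meng and Popa \cite{MeP}, and Huang and Jiang \cite{HJ}, building on \cite{Ch}, showed that $\dim\Sing\gT=g-3$ characterizes hyperelliptic Jacobians. Grushevsky and Shatsila \cite{GS} proved the $\Gamma_{00}$ conjecture. We use both results to prove the conjecture on $N_{g-4}$. All varieties are complex, and there is no genericity or simplicity assumption.

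\begin{thm}\label{T:main}
Let $(A,\gT)$ be a ppav of dimension $g\geq4$ with no vanishing thetanull. Then $(A,\gT)$ is the Jacobian of a smooth curve if and only if $\dim\Sing\gT\geq g-4$.
\end{thm}

The theorem has the following two consequences.

\begin{cor}
For every $g\geq4$, the closure of $J_g$ is the closure of $N_{g-4}\sm\gth_{\rm null}$. All other components of $N_{g-4}$ lie in $\gth_{\rm null}$.
\end{cor}
\begin{proof}
A generic curve has no vanishing thetanull.
\end{proof}

\begin{cor}
Let $(A,\gT)\in N_{g-4}\sm\gth_{\rm null}$. The tangent cones at the double points of $\gT$ span the space $I_2(C)$ of quadrics through a canonical curve $C$ whose Jacobian is $(A,\gT)$. They cut out $C$ unless $C$ is trigonal or a plane quintic.
\end{cor}
\begin{proof}
Hyperelliptic curves of genus at least $3$ have vanishing thetanulls. Apply Theorem~\ref{T:main}, Green's theorem \cite{G}, and the Enriques--Babbage theorem.
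\end{proof}

Here is the plan of the proof. Section~\ref{S:sub} gives two criteria for a thetanull to vanish. Section~\ref{S:conv} starts from the key observation of \cite{MeP} and \cite{HJ}: exchanging the factors acts trivially on the convolution square of $\cO_A(\gT)$. They apply it to ideals $I_X$ for which no twist of $I_X(2\gT)$ by $\Pic^0A$ has higher cohomology. That hypothesis fails for the singular locus of a generic Jacobian, so we construct a map $\kappa$ out of the higher cohomology and control it by depth estimates. Section~\ref{S:end} shows that when only the top cohomology matters, one gets either a vanishing thetanull or a surface in the base locus of $\Gamma_{00}$.

The depth estimates can fail along Abelian subvarieties, and most of the paper deals with this. Section~\ref{S:base} bounds the base loci of the polarizations induced on Abelian subvarieties. Section~\ref{S:hodge} introduces the ideal we use, and restricts its cohomology by Hodge theory and B\'ezout's theorem. Sections~\ref{S:free} and~\ref{S:ell} treat the borderline cases, and Section~\ref{S:proof} concludes. We do not classify the components of $N_{g-4}$ inside $\gth_{\rm null}$.

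\section{Abelian subvarieties and vanishing thetanulls}\label{S:sub}

\begin{ntt}
We take $\gT$ symmetric, and write $L=\cO_A(\gT)$, with section $\gth$ and class $\ell$. For $a\in A$ we write $L_a=\cO_A(\gT+a)=L\ot P_a$, with section $\gth_a$. The theta dual of a closed set $Y$ is $V(Y)=\{a:Y-a\subset\gT\}$. The {\em stabilizer} of a subvariety means the identity component of its group of translations. A {\em coset} is a translate of an Abelian subvariety.

For an Abelian subvariety $B$ with complement $B'$ we always write
\[
m=\dim B,\qquad n=\dim B',\qquad p:A\to A/B',\qquad q:A\to A/B,\qquad K=B\cap B'.
\]
The $P_a$ with $a\in B$ are the pullbacks of $\Pic^0(A/B')$. The {\em degree} of $B$ is $\delta=h^0(L_B)=h^0(L_{B'})$, where $L_B=L|_B$. We have $|K|=\delta^2$, and on $B\times B'$
\begin{equation}\label{E:sum}
\gth=\sum_{j=1}^\delta s_jt_j
\end{equation}
for bases $s_j$ of $H^0(L_B)$ and $t_j$ of $H^0(L_{B'})$ (see \cite{D1}). Thus for $Y\subset B'$ we have $B+Y\subset\gT$ if and only if $Y\subset\Bs|L_{B'}|$. Likewise, $B+Y\subset\Sing\gT$ if and only if all the $t_j$ are singular along $Y$.
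\end{ntt}

We will use the addition theorem (\cite{D3}, VIII.2.2): if $Y,V$ are subvarieties and $B$ is the stabilizer of $Y-V$, then
\begin{equation}\label{E:add}
\dim q(Y-V)=\dim q(Y)+\dim q(V).
\end{equation}
If the reflection $z\mapsto2x-z$ preserves a line bundle, we lift it so that it is the identity on the fiber at $x$. This defines sections which are {\em even} or {\em odd at $x$}.

\begin{lma}\label{L:null}
Assume that $K$ has exponent $2$. Then $A$ has a vanishing thetanull in each of the following cases:
\begin{enumerate}
\item neither $L_B$ nor $L_{B'}$ is twice a principal polarization;
\item the reflection in some $x\in\Bs|L_{B'}|$ preserves $L_{B'}$, and some nonzero section is even at $x$.
\end{enumerate}
\end{lma}
\begin{proof}
(1) A polarization of type $(1,\ldots,1,2,\ldots,2)$ has a symmetric representative all of whose sections are even (\cite{BL}, 4.6.6). If the type contains a $1$, there is a $2$-torsion point at which they are all odd. Take such a point in each of $B$ and $B'$. By \eqref{E:sum}, $\gth$ vanishes and is even at their sum.

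(2) Here $2x\in K$. Choose the $t_j$ to be eigenvectors, with $t_1$ even. The points $u\in B$ with $2u=-2x$ give $2$-torsion points $u+x\in\gT$, at which $\gth$ has the parity of $s_1$ at $u$. If this parity does not depend on $u$, then $L_B$ is the square of a symmetric bundle for the reflection in $u$. That bundle is principal, so $s_1$ is even. In all cases some $u+x$ is even.
\end{proof}

\section{Convolution with the theta bundle}\label{S:conv}

In this section and the next, $(A,\gT)$ is an arbitrary ppav.

\begin{ntt}
Let $\mu:A\times A\to A$ be the addition and $C*C'=R\mu_*(C\boxtimes C')$. The Fourier--Mukai transform $\widehat C$ has derived fiber $R\Gamma(C\ot P_a)$ at $a$. It takes $*$ to $\ot$, and $\widehat L=L^{-1}$.

Let $X\subset A$ be a nonempty closed subscheme of dimension $d$ and codimension $c\geq2$. Put $F=I_X\ot L$ and $G=L|_X$, and let $u:L\to G$ be the restriction. The derived fiber of $F*L$ at $s$ is $R\Gamma(I_X\ot L^2\ot P_s)$. For $i\geq1$ put
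\[
V^i=\{s:H^i(I_X\ot L^2\ot P_s)\neq0\},\qquad T=\tau_{\geq1}(F*L),\qquad T^i=\cH^i(T).
\]
The sheaf $T^i$ is supported on $V^i$ and vanishes for $i>d+1$. We assume that each $V^i$ is a finite union of cosets and that $V^{d+1}$ is finite. Let $r$ be the length of $T^{d+1}$. The map $F*L\to T^{d+1}[-d-1]$ is the convolution with $L$ of the second arrow in a triangle
\begin{equation}\label{E:Q}
Q\to F\to\mathcal U\ot L^{-1}[c-1],
\end{equation}
where $\mathcal U$ is a homogeneous bundle of rank $r$. So $Q*L=\tau_{\leq d}(F*L)$.
\end{ntt}

\begin{prd}\label{PD:kappa}
Let $\sigma$ exchange the factors. The map
\[
(1-\sigma)\circ(1*u):G*L\to G*G
\]
factors uniquely through a map $\kappa:T[1]\to G*G$. For $y\in X$ let $G_y$ be the translate of $G$ by $y$. Restricting the second factor to $y$ gives $\kappa_y:T[1]\to G_y$. On cohomology twisted by $P_a$, the composite $G*L\to G_y$ is
\begin{equation}\label{E:kappa}
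\alpha\ot\gth_a\longmapsto\gth_a(y)\,\alpha-\alpha(y)\,\gth_a,
\end{equation}
where $\alpha(y)=0$ for classes of positive degree.
\end{prd}
\begin{proof}
As in \cite{MeP}, the bundle $L*L$ is simple and $\sigma$ fixes $\gth\boxtimes\gth$, so $\sigma=1$ on $L*L$. Hence our map kills $L*L$ and factors through the cone $F*L[1]$. As $G*G$ has no cohomology in negative degrees, it factors further through $T[1]$, and both factorizations are unique. Formula \eqref{E:kappa} is the K\"unneth formula.
\end{proof}

\begin{dfn}
A $d$-dimensional component $Y$ of $X$ is {\em free} if $\kappa_y$ vanishes on $(\tau_{\leq d}T)[1]$ for very general $y\in Y$. We call $X$ {\em tame} if $\dim V^i\leq d+1-i$ for all $i\geq1$.
\end{dfn}

If $Y$ is free then $\kappa_y$ factors through $T^{d+1}[-d]$. When $\gth_a(y)\neq0$, the kernel of \eqref{E:kappa} is spanned by $\gth_a$. Therefore
\begin{equation}\label{E:vanish}
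H^j(F\ot P_a)=0\ \text{ for }j\leq d,\qquad h^{d+1}(F\ot P_a)\leq r\qquad(a\notin V(Y)).
\end{equation}

\begin{lma}\label{L:depth}
Let $\mathcal E$ be a coherent sheaf, $Y$ a subvariety, $B+b$ a coset, and $e=\dim q(Y)$. For general $y\in Y$, the translate $\mathcal E_y$ has depth at least $e$ at all scheme points of $B+b$. Equality occurs only at generic points of $(Y^*+y)\cap(B+b)$, where $Y^*$ is an associated subvariety of $\mathcal E$ with $q(Y^*)=q(b-Y)$.
\end{lma}
\begin{proof}
Choose $e$ functions on $A/B$ which are local coordinates on $q(b-Y)$ at a general point. By generic flatness, their differences with their values at $q(b-y)$ form a regular sequence on $\mathcal E$. The associated points of the quotient are the generic points of the fibers of the associated subvarieties $Y^*$ of $\mathcal E$. Such a point lies over $q(b-y)$ only if $q(Y^*)=q(b-Y)$.
\end{proof}

The obstructions to freeness lie in the groups $\Ext^{i-1}(T^i,G_y)$ with $i\leq d$. So $Y$ is free if $\dim q(Y)\geq i$ for every component $B+b$ of each such $V^i$. In particular, {\em if $X$ is tame then $Y$ is free, unless it is invariant under some $B\neq0$ for which $V^{d+1-m}$ contains a coset of $B$.}

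\begin{prp}\label{P:split}
Let $V$ be the intersection of the $V(Y)$ over a nonempty set of free components.
\begin{enumerate}
\item If $r=0$ then $\widehat Q$ is supported on $V$.
\item The same holds if $d\geq1$, $\dim V\leq g-2$, and either $X$ is tame or $\kappa$ vanishes on $(\tau_{\leq d}T)[1]$.
\item If $\dim V\leq c-1$ then $\widehat F$ is a sheaf placed in degree $d+1$, with no associated subvariety of dimension less than $c-1$. Moreover $X$ is Cohen--Macaulay of pure dimension $d$.
\end{enumerate}
\end{prp}
\begin{proof}
(1) This is \eqref{E:vanish}.

(2) Off $V$, the cohomology of $\widehat G$ consists of $\widehat L$ in degree $0$ and the vector bundle $\cR=\cH^{d+1}(\widehat F)$ in degree $d$. Projecting onto a K\"unneth component, $\widehat\kappa$ gives a left inverse $\rho$ of $\cR\ot\widehat L\to\cH^{d+1}(\widehat T)$.

We claim that $\rho$ factors through $\widehat{T^{d+1}}$. This is clear if $\kappa$ vanishes on $(\tau_{\leq d}T)[1]$. If $X$ is tame, the transform of $\tau_{\leq d}T$ lives in degrees at most $d+1$, so $\cH^{d+1}(\widehat T)\to\widehat{T^{d+1}}$ is onto. Its kernel is killed by $\widehat\kappa_y$ for $y$ very general in a free component. Since $\widehat\kappa_y$ is $\rho$ times the nonzero section $a\mapsto\gth_a(y)$, the claim follows.

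So $\cR\ot\widehat L$ is a direct summand of $\widehat{T^{d+1}}$ off $V$. The idempotent extends over $V$, and the complementary summand is the transform of a summand $T'$ of $T^{d+1}$. The map $\cR\ot\widehat L\to\widehat{T'}$ vanishes generically, hence everywhere. As $\cR$ is the top cohomology of $\widehat F$, the map $F*L\to T'[-d-1]$ vanishes. Hence $T'=0$.

(3) Locally $\widehat F$ is a complex of free modules in degrees $0,\ldots,d+1$, and it is exact in degrees at most $d$ outside codimension $d+1$. The acyclicity lemma gives the first statement. For $D$ ample, $H^j(F(-D))$ is the $j$th cohomology of $\widehat F$ tensored with a vector bundle, so it vanishes for $j\leq d$. Hence $H^j(G(-D))=0$ for $j<d$, which gives the second statement.
\end{proof}

The next lemma is the Chern character argument of \cite{MeP}, which treats the case $r=0$.

\begin{lma}\label{L:chern}
Assume that $\widehat Q$ is supported on a closed set $V$, and let $Y$ be a $d$-dimensional component of $X$. Put $j=c-2$ if $r=1$, and $j=c-1$ otherwise. Then $V$ contains a subvariety $V'$ of dimension $j$ with $\dim(Y-V')=d+j$.
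\end{lma}
\begin{proof}
By \eqref{E:Q}, $\ch_j(Q)=(1-(-1)^{c-1-j}r)\,\ell^j/j!\neq0$. So $\ch_{g-j}(\widehat Q)$ is a nonzero multiple of $\ell^{g-j}$, and it is represented by a rational cycle on $V$. The Pontryagin product of $[Y]$ with $\ell^{g-j}$ is nonzero, so some component of this cycle has the required property.
\end{proof}

\section{Producing a thetanull or a Jacobian}\label{S:end}

We now assume that $X$ is a symmetric subscheme of $\gT$. For a complex $C$ which is equivariant under $-1$, let $\Lef(C)$ be the supertrace of $-1$ on its cohomology. We linearize $L$ so that $\gth$ is invariant. Then $-1$ acts on the fiber of $L$ at a $2$-torsion point by the parity of that point. We have $\Lef(L)=1$, and all sections of $L^2$ are invariant. If all $2$-torsion points of $X$ are odd, the holomorphic Lefschetz formula gives $\Lef(G\ot L)=-\Lef(G)$, that is
\begin{equation}\label{E:lef}
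\Lef(F)+\Lef(F\ot L)=1+2^g.
\end{equation}

\begin{lma}\label{L:div}
If $\widehat C$ is supported in dimension at most $k$, then $2^{g-k}$ divides $\Lef(C)$.
\end{lma}
\begin{proof}
$\Lef(C)$ is the supertrace on the derived fiber of $\widehat C$ at $0$. By additivity it suffices to treat a module $\cO_{A,0}/I$ of dimension at most $k$, with $I$ invariant. Its supertrace is the value at $t=-1$ of $(1-t)^g$ times its Hilbert series, and this polynomial is divisible by $(1-t)^{g-k}$.
\end{proof}

\begin{prp}\label{P:gv}
Assume that all the $V^i$ are empty and that $\widehat F$ is supported in dimension at most $c-1$. If $c=4$ and $g\geq5$, or $c=5$ and $g\geq7$, then $X$ contains an even $2$-torsion point.
\end{prp}
\begin{proof}
We have $\ch(F)=\sum_{j<c}\ell^j/j!$, so $\Lef(F\ot L)=\chi(F\ot L)=\sum_{j<c}\binom gj$. If \eqref{E:lef} held, $2^{g-c+1}$ would divide $\sum_{0<j<c}\binom gj$. For $c=4$ this sum is $g(g^2+5)/6$, whose $2$-adic valuation is less than $g-3$. For $c=5$ it is less than $2^{g-4}$ when $g\geq15$. For $7\leq g\leq14$ its values are $98$, $162$, $255$, $385$, $561$, $793$, $1092$, $1470$, and none is divisible by $8$.
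\end{proof}

\begin{prp}\label{P:end}
Assume that $c=4$, $g\geq5$, and that $\widehat Q$ is supported on a set $V$ as in Proposition~\ref{P:split} with $\dim V\leq2$. Then $T^{d+1}$ is the structure sheaf of a $2$-torsion point $b\in V(X)$. Moreover:
\begin{enumerate}
\item if $b\neq0$, then $X\cup(X+b)$ contains an even $2$-torsion point;
\item if $b=0$, $A$ is indecomposable, and $X$ is reduced and contained in $\Sing\gT$, then $A$ is a Jacobian.
\end{enumerate}
\end{prp}
\begin{proof}
Lemma~\ref{L:chern} gives $r=1$, and $b=-b$ by symmetry. The map $F\to L_b^{-1}[3]$ in \eqref{E:Q} corresponds to a map $\eta:L\ot L_b|_X\to\omega_X$. By Proposition~\ref{P:split}(3), $\widehat Q$ is a single sheaf in degree $d+2$, and by Lemma~\ref{L:chern} its support $\Sigma$ has dimension $2$. So $Q$ and $Q*L$ are perfect of amplitude $[-2,0]$.

Dualizing \eqref{E:Q}, we see that $\eta$ is onto. As $X$ is Cohen--Macaulay, $\eta$ is an isomorphism. By duality, $a\in\Sigma$ if and only if $\eta\gth_{b-a}=0$, i.e.\ $X\subset\gT+b-a$. Since $H^0(F)\neq0$ we have $0\in\Sigma$, so $b\in V(X)$. Finally $\ch(F)=2+\ell^2-e^{-\ell}$, so
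\[
\chi(F\ot L)=g^2-g+2.
\]

(1) Suppose not. Then the $2$-torsion points of $X$ are odd for both $L$ and $L_b$, where $L_b$ is linearized by $\gth_b$. As $b\neq0$, the sheaf $F\ot L$ has no higher cohomology, so $\Lef(F\ot L)=g^2-g+2$. Hence
\[
\Lef(L\ot L_b|_X)=\Lef(\cO_X)=\Lef(L^2|_X)=2^g-g^2+g-2\neq0.
\]
Serre duality gives $\Lef(\omega_X)=(-1)^d\Lef(\cO_X)$, so $-1$ multiplies $\eta$ by $(-1)^d$. Also $\Lef(\omega_A\ot L_b^{-1})=(-1)^g$. So the third term of \eqref{E:Q} has Lefschetz number $-1$, and $\Lef(F)\equiv-1$ modulo $2^{g-2}$ by Lemma~\ref{L:div}. By \eqref{E:lef}, $2^{g-2}$ divides $g(g-1)$. This is false for $g\geq5$.

(2) The triangle gives $H^i(F\ot L)\cong H^{i+3}(\cO_A)$ for $i\geq1$, and a surjection $\epsilon:H^0(F\ot L)\to H^3(\cO_A)$. From the value of $\chi(F\ot L)$ we get $\dim\ker\epsilon=1+\binom{g+1}2$. For $a\in V(X)$ the class $\epsilon(\gth_a\gth_{-a})$ comes from $\Ext^3(L_a,\cO_A)=0$. So $\ker\epsilon$ contains these products, and in particular $\gth^2$.

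For $v,w\in T_0A\cong H^1(\cO_A)$ put $s_{vw}=\gth\,\partial_v\partial_w\gth-\partial_v\gth\,\partial_w\gth$. Up to sign, this is the value at $t=0$ of
\[
(\gth\,\partial_w\gth_{tv}-\gth_{tv}\,\partial_w\gth)/t\in H^0(I_X\ot L^2\ot P_{tv}).
\]
Hence $v\wedge\epsilon(s_{vw})=0$. By exactness of the Koszul complex, $\epsilon(s_{vw})=v\wedge\beta(w)$ for a linear map $\beta$. The symmetry of $s_{vw}$ gives $w\wedge\beta(v)=v\wedge\beta(w)$, so $v\wedge w\wedge\beta(w)=0$ for all $v$. Thus $\epsilon(s_{ww})=w\wedge\beta(w)=0$ for all $w$.

As $A$ is indecomposable, $\gth^2$ and the $s_{vw}$ span a space of dimension $1+\binom{g+1}2$. This space is therefore $\ker\epsilon$. By Riemann's addition formula, $\gth_a\gth_{-a}$ lies in it if and only if $a$ is a base point of the system $\Gamma_{00}\subset|2\gT|$ of divisors of multiplicity at least $4$ at $0$. So $\Bs\Gamma_{00}$ contains the surface $V(X)$. By \cite{GS}, Theorem 1, an indecomposable ppav with $g\geq4$ and $\dim\Bs\Gamma_{00}>0$ is a Jacobian.
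\end{proof}

\section{Base loci of the induced polarizations}\label{S:base}

\begin{dsc}[Standing assumption]
From now on $(A,\gT)$ is a counterexample to Theorem~\ref{T:main}: it lies in $N_{g-4}$, has no vanishing thetanull, and is not a Jacobian. By the known cases, $g\geq6$. Products have vanishing thetanulls, so $A$ is indecomposable. By \cite{EL} the divisor $\gT$ is normal with rational singularities, and by \cite{MeP}, \cite{HJ} we have $\dim\Sing\gT=g-4$. We call the components of $\Sing\gT$ of this dimension {\em main components}. For $0\neq B\neq A$, the system $|L_B|$ has no fixed divisor, since $A$ has no principal factor.
\end{dsc}

Fix such a $B$, with base ideal $\fb$. There are an isogeny from $B$ onto a ppav $(P,\gT_P)$ and a subgroup $H\subset P$ of order $\delta$, with the same exponent as $K$, such that the divisors $\gT_P+h$, $h\in H$, pull back to a basis of $|L_B|$. The multiplier ideals $\cJ(\fb^\lambda)$ descend to $H$-invariant ideals on $P$, and we apply Section~\ref{S:conv} to their zero schemes. For a component $Y$ we take $V=V(Y+H)$. Then $Y-V$ lies in the image of $\Bs|L_B|$, so it has codimension at least $2$. By Lemma~\ref{L:chern}, it cannot happen that all the $Y+h$ are free and $r=0$. Together with Nadel vanishing this shows that
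\begin{equation}\label{E:lct}
\cJ(\fb^\lambda)=\cO_B\qquad\text{for }\lambda<2.
\end{equation}

\begin{lma}\label{L:tame}
Assume that the zero scheme of $\cJ(\fb^2)$ is nonempty, of codimension $c$, and let $Y$ be a component of codimension $c$. Then this scheme is tame. Moreover there are complementary $B_1,B_2\subset B$, with $B_1$ possibly zero, such that:
\begin{enumerate}
\item $Y=B_1+Y_2$ with $Y_2\subset\Bs|L_{B_2}|$;
\item if $\fa$ is the restriction of $|L_B|$ to a general coset of $B_2$ and $k=\dim B_2$, then $H^{k-c+1}(\cJ(\fa^2)\ot L^2\ot P_b)\neq0$ for some torsion point $b$;
\item the image of the map defined by $\fa$ has dimension at most $c-1$.
\end{enumerate}
\end{lma}
\begin{proof}
On a log resolution $\pi$ with moving part $D$ we have $\cJ(\fb^2)\ot L^2=R\pi_*\omega(2D)$. This is a summand of the direct image of the canonical bundle of a double cover. By \cite{GL}, \cite{PPS}, the components of its loci $V^i$ are torsion cosets $B_1+b$, and along such a component the $i$th direct image of the twist by $P_b$ on $B/B_2$ is nonzero. It is torsion free by \cite{K}. So $H^i\neq0$ on a general coset of $B_2$, which forces $i\leq k-c+1$. This is tameness.

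Equality must hold for some $B_1$ which stabilizes $Y$, since otherwise all the $Y+h$ are free and $r=0$. This gives (2). Part (1) follows from $B'+B_1+Y_2\subset\gT$, and (3) follows from (2) by Kawamata--Viehweg vanishing.
\end{proof}

\begin{prp}\label{P:codim2}
If $\Bs|L_B|$ has codimension $2$, then $B'$ is an elliptic curve of degree $2$.
\end{prp}
\begin{proof}
Take $B_0\subset B$ minimal such that $\Bs|L_{B_0}|$ has codimension $2$. Lemma~\ref{L:tame} applies to it with $c=2$, and $B_1=0$ by minimality. So $|L_{B_0}|$ maps $B_0$ to a curve. Its general member is then a sum of at least $h^0(L_{B_0})-1$ algebraically equivalent divisors. A proper multiple of an ample class has no base points, so $B_0$ has degree $2$. By Lemma~\ref{L:null}(1) its complement is an elliptic curve, and hence $B_0=B$.
\end{proof}

\begin{lma}\label{L:codim3}
In Lemma~\ref{L:tame} we have $c\neq3$.
\end{lma}
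\begin{proof}
Assume $c=3$. We show that $L_{B_2}$ is numerically a proper multiple, contradicting Lemma~\ref{L:tame}(1). Pass to the cyclic cover $\tilde B_2$ of the coset which trivializes $P_b$. The base locus of $\fa$ has codimension $3$, so the image is a surface. Let $S$ be a resolution of the Stein factorization, with hyperplane class $D$. By \cite{K},
\[
H^{k-2}(\tilde B_2,\cJ(\fa^j)\ot L^j)=H^0(S,K_S+jD)\qquad(j=1,2).
\]
Hence $h^0(K_S+2D)\neq0$, and $h^0(K_S+D)=0$ by \eqref{E:lct}.

The closure of a general fiber of $\tilde B_2\dashrightarrow S$ contains a component of the base locus. So every morphism from $\tilde B_2$ which factors rationally through $S$ is constant. In particular $S$ is regular, and the general curve in $|D|$ is rational. Thus $|D|$ maps $S$ birationally onto a surface of minimal degree, which is not a plane since $h^0(K_S+2D)\neq0$. It is not a smooth scroll either: the ruling would give a map $\tilde B_2\dashrightarrow\BP^1$ defined outside codimension $3$, hence a morphism.

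So it is a cone or the Veronese surface, and $D$ is a proper multiple of a ruling or of a conic. The cyclic covering group fixes some ruling or conic. No divisor of $\tilde B_2$ is contracted to a point, so the pullback of this curve descends to a divisor of which $L_{B_2}$ is a proper multiple.
\end{proof}

\begin{prp}\label{P:stab}
The stabilizer of a main component is zero or an elliptic curve of degree $2$.
\end{prp}
\begin{proof}
Let $B\neq0$ be the stabilizer of $Y=B+Y_2$. Then $Y_2\subset B'$ has codimension $4$ and zero stabilizer, and all sections of $L_{B'}$ are singular along it. We use the constructions above for $B'$. Suppose that $\Bs|L_{B'}|$ has codimension at least $3$. By Lemma~\ref{L:codim3}, $Y_2$ is a component of maximal dimension of the zero scheme of $\cJ(\fb^2)$, and it is free by tameness. If $n\geq5$, Proposition~\ref{P:split}(2) and Lemma~\ref{L:chern} give a base component of codimension at most $2$, a contradiction.

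If $n=4$, we get an orbit $x+H\subset\Sing\gT_P$, which contains a point of multiplicity exactly $2$ by \eqref{E:lct}. It suffices to see that this orbit consists of $2$-torsion points, or is a pair $\pm x$. In either case $K$ has exponent $2$, the reflection in $x$ permutes the $\gT_P+h$, and some section is even at $x$. This contradicts Lemma~\ref{L:null}(2).

Note first that an orbit of a nonzero group inside an Abel--Jacobi curve of genus at least $2$ consists of Weierstrass points of a hyperelliptic curve, because $(z+h)+(z-h)\sim2z$. Suppose that $P$ is indecomposable. If it is not a Jacobian, its singular points are $2$-torsion \cite{B}. If it is a Jacobian, $\Sing\gT_P$ is $\{\pm x\}$ or an Abel--Jacobi curve, and we are done.

Otherwise $P=\prod P_j$ with $P_j$ indecomposable, and $H$ has nonzero image in each $P_j$. The mean multiplicity of $\gT_{P_j}$ on the image of the orbit is at most $\frac12\dim P_j$, with equality only if this image consists of $2$-torsion points. This is clear in dimension $1$, follows from the remark above in dimension $2$, and holds in dimension $3$ because there is at most one singular point, which is a double point. The means add up to at least $2$, so equality holds for every $j$.

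Thus $\Bs|L_{B'}|$ has codimension $2$, and Proposition~\ref{P:codim2} applies.
\end{proof}

\section{A Hodge ideal of the theta divisor}\label{S:hodge}

We put $d=g-4$, and use Saito's mixed Hodge modules \cite{S1}.

\begin{ntt}
On $\cO_A(*\gT)$ we have $F_0=L$ and $F_1=I_1(\gT)\ot L^2$, where $I_1(\gT)$ is the first Hodge ideal \cite{MP}. The weight filtration starts with $W_g=\cO_A$, and $M=W_{g+1}/W_g$ is a Tate twist of $IC_\gT$. The quotient $N=\cO_A(*\gT)/W_{g+1}$ is supported on $\Sing\gT$, and $F_0N=0$ because the singularities are rational. We define a symmetric subscheme $Z$ by
\[
F_1W_{g+1}=I_Z\ot L^2;
\]
this is a weighted Hodge ideal in the sense of \cite{O}. Then $F_1N=(I_1(\gT)/I_Z)\ot L^2$. The lowest Hodge piece of a module supported on a reduced subvariety is killed by its ideal, so $Z$ is reduced wherever $I_1(\gT)$ is trivial.

For each strict support $Y'$ of the pure module $W_{g+2}N$, let $S_{Y'}\subset L^2|_Z$ be the piece $F_1$ of the corresponding summand. It is torsion free on $Y'$. Unless we say otherwise, the notation of Section~\ref{S:conv} now refers to $X=Z$.
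\end{ntt}

\begin{lma}\label{L:odp}
The zero scheme of $I_1(\gT)$ has codimension at least $6$. Along a main component, $\gT$ is generically a family of ordinary double points.
\end{lma}
\begin{proof}
No twist of $I_1(\gT)\ot L^2$ by $\Pic^0A$ has higher cohomology (\cite{MP}, Theorem 28.2). By \cite{MeP}, \cite{HJ}, if the zero scheme is nonempty of codimension $c$, then it is integral, nondegenerate and of minimal class, and the transform of $I_1(\gT)\ot L$ is supported in dimension $c-1$. Proposition~\ref{P:gv} excludes $c=4,5$, except for $(c,g)=(5,6)$. In that case $A$ would be a Jacobian by the Matsusaka--Ran criterion.

Finally, $I_1$ is trivial exactly where the minimal exponent is at least $2$ \cite{S3}. The only isolated hypersurface singularity in $\BC^4$ with this property is the ordinary double point.
\end{proof}

For an ordinary double point in $\BC^4$, the module $N$ has rank one and $F_1N\neq0$. So the main components are exactly the $d$-dimensional components of $Z$.

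By \cite{PS}, \cite{PPS}, the graded pieces of the de Rham complex of a pure Hodge module of geometric origin on an Abelian variety have the following properties. Their cohomological support loci are finite unions of torsion cosets, which are proper in nonzero degree. Their transforms are locally given by the linear complexes of cup products with $H^1(\cO)$. For $s\neq0$ and $i\geq1$, the group $H^i(I_Z\ot L^2\ot P_s)$ is the $i$th cohomology of the twist by $P_s$ of the piece
\[
[\gr_0^FM\ot T_A\to\gr_1^FM],
\]
because $L\ot P_s$ and $\omega_\gT\ot P_s$ have no higher cohomology. So these properties apply to the $V^i$.

\begin{prd}\label{PD:supp}
Let $B+b$ be a torsion coset with $0\neq B\neq A$, let $\chi$ be the local system of $P_b$, and let $i\geq1$. Let $M_i$ be the sum of the simple summands of $\cH^ip_+(M\ot\chi)$ which are not local systems on $A/B'$. Let $\cM_i$ be its Hodge piece at the level of $F_1M$. Then:
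\begin{enumerate}
\item The connecting map $\bigoplus_{Y'}R^{i-1}p_*(S_{Y'}\ot P_b)\to\cM_i$ is split surjective. The summand of $Y'$ is torsion free on $p(Y')$, and maps to the part with strict support $p(Y')$.
\item If $s\in B+b$ lies in no smaller torsion coset, then $H^i(I_Z\ot L^2\ot P_s)=H^0(\cM_i\ot P_{s-b})$.
\item If the part of $\cM_i$ with strict support $Y_1$ is nonzero, then either $Y_1=A/B'$ and $i\leq n-3$, or $Y_1$ is a divisor and $i\leq n-2$.
\end{enumerate}
\end{prd}
\begin{proof}
As $A\sm\gT$ is affine, $\cH^ip_+(\cO_A(*\gT)\ot\chi)=0$. The direct images of $\chi$ are local systems, so $\cH^{i-1}p_+(N\ot\chi)\to M_i$ is onto. By weights we may replace $N$ by $W_{g+2}N$. Semisimplicity and \cite{S2} give (1), and show that $\cM_i$ is the lowest Hodge piece. The decomposition theorem and generic vanishing give (2).

For a complex $C$ of mixed Hodge modules, let $h(C)$ be the largest $k$ with $\gr^F_{-k}\DR(C)\neq0$. For a simple module this is the dimension of the support plus the largest Hodge index of its variation. It does not increase under proper direct images, under restriction to closed subsets, or on passing to subquotients of the cohomology.

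Give $IC_\gT$ weight $g-1$, and let $N^\vee$ be the kernel of $\BQ_\gT[g-1]\to IC_\gT$, which is dual to $N$. A simple factor of $N^\vee$ with support of dimension $w$ is given by a variation of weight at most $g-2-w$. Its Hodge indices are at least $1$ because $F_0N=0$. By Hodge symmetry they are at most $g-3-w$. So $h(N^\vee)\leq g-3$. Hence $h(IC_\gT|_\Sigma)\leq g-3$ for every closed $\Sigma\subset\gT$ of dimension at most $g-3$.

A summand as in (3) has $h=g-2$, and it is a summand of the direct image of $(IC_\gT\ot\chi)|_\Sigma$ for $\Sigma=\gT\cap p^{-1}Y_1$. So $\dim\Sigma\geq g-2$. This means that $Y_1$ has codimension at most $1$, or is the image of a codimension $2$ component of $\Bs|L_B|$. By (1) we also have $\dim Y_1+i-1\leq d$, which gives the bounds on $i$. In the codimension $2$ case it gives $n\geq2$, contrary to Proposition~\ref{P:codim2}.
\end{proof}

\begin{prp}\label{P:red}
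Assume that $Y_1$ is a divisor and $i=n-2$ in \ref{PD:supp}(3). Then:
\begin{enumerate}
\item $|L_{B'}|$ has no base points, unless it has type $(1,2,\ldots,2)$ and $m=n-1$. In that case its base scheme is finite and reduced.
\item $m\geq2$, and no main component $Y'$ has $p(Y')=Y_1$ and $\dim q(Y')=n-3$.
\end{enumerate}
\end{prp}
\begin{proof}
Let $D$ be the fiber of $\gT$ over a general $t\in Y_1$. It is a divisor in a coset of $B'$. The summand in question contributes to $H^{n-m-1}(D,IC_\gT\ot\chi)$. This group is $H^{2n-2}(D,\chi)$, since $N^\vee|_D$ has cohomology only in degrees at most $n-m-2$. If $\chi$ is trivial on $B'$, one dimension of it comes from a local system. It follows that $D$ is reducible, or else $\chi|_{B'}$ has order $k\geq2$ and is trivial on the normalization of $D$.

So the pullback of $D$ to the cover defined by $\chi$ is reducible. Let $\gth'$ be the derivative of $\gth$ transverse to $Y_1$. The zeros of $\gth'$ on a multiple component, or on the intersection of two components, are singular points of $\gT$. Hence $D$ is reduced. By Lemma~\ref{L:odp} the pairwise intersections of components, cut by $\gth'=0$, form a reduced cycle. Let $X_t\subset D$ be its image, which has dimension $n-3$.

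A non-ample component of $D$ sweeps out a divisor in $\gT$ with the same stabilizer. By Proposition~\ref{P:codim2} this stabilizer is an elliptic curve of degree $2$.

(1) If $D=D'+D''$, then $(D'+v')+(D''+v'')\sim D$ for $(v',v'')$ in an Abelian variety whose two projections have codimension at most $1$. A base point would force a component of $D$ to be a coset, which is impossible as $n\geq3$.

If $D$ is irreducible, its pullback is a sum of $k$ distinct translates of an irreducible ample divisor $D'$, and $\delta=k^{n-1}h^0(D')$. A base point gives a linear relation, with nonzero coefficients, among the evaluations at its $k$ preimages. Pass general translates of $D'$ through $k-2$ of them. Then the other two are not separated by a system numerically equivalent to $2D'$. By the theorems of Ohbuchi and on the Kummer map (\cite{BL}, 4.5.5 and 4.8.1), $D'$ is principal and there is only one such system. So $k=2$, and the base points are those whose preimages are opposite. They are reduced because the Kummer map is an immersion there. The type is $(1,2,\ldots,2)$, and Lemma~\ref{L:null}(1) gives $m=n-1$.

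(2) Suppose that $m=1$, or that such a $Y'$ exists. In the second case $Y'=\Phi+Y_2$, where $\Phi\subset B$ is a prime divisor over $Y_1$. By (1), $Y_2\not\subset\Bs|L_{B'}|$; note that $n\geq4$ in the exceptional case. So $L_B-2\Phi$ is effective. For $m=1$ we let $\Phi$ be a point.

For an Abelian subvariety $B_0$, let $\ell_{B_0}$ be the nef class which agrees with $\ell$ on $B_0$ and vanishes on the complement. If $\Phi$ is ample put $\gamma=\ell_B^{m-1}/m!$. Otherwise its stabilizer is an elliptic curve $E$ of degree $2$, by Proposition~\ref{P:stab}, and we put $\gamma=\ell_E(\ell_B-\ell_E)^{m-2}/(m-1)!$. In both cases $\gamma\ell_B=\ell_B^m/m!$. Let $\alpha=\gamma\cdot Y_1$, computed on $A/B'$. Then $\alpha=\gamma\cdot\Phi/|K_0|$, where $K_0\subset K$ is the subgroup preserving $\Phi$. In the ample case $|K_0|\leq\Phi^m/m!$, so $\alpha\geq2^{m-1}$. In the other case we apply the same bound on $B/E$, and use $\ell\cdot E=2$ and $|K\cap E|\leq4$, to get $\alpha\geq2^{m-3}$. In all cases
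\begin{equation}\label{E:alpha}
\alpha\geq\max(2^{m-3},\tfrac12).
\end{equation}

Suppose first that $D=D'+D''$, where $D'$ is a component with stabilizer $E'\neq0$. Then $D'^{\,n-1}D''\geq2(n-1)!$. Likewise $D'D''^{\,n-1}\geq2(n-1)!$ if $D''$ is not ample, and $D''^{\,n}\geq n!$ if it is. By log concavity, $D'^{\,j}D''^{\,n-j}\geq2(n-1)!$ for $0<j<n$. For $\gamma'=\ell_{E'}(\ell_{B'}-\ell_{E'})^{n-2}/(n-1)!$ we get
\[
D'\cdot\gamma'=\frac{D'\cdot D^{n-1}}{(n-1)\,(n-1)!}\geq\frac{2(2^{n-1}-1)}{n-1}.
\]
The variety swept out by $D'$ is a component of $\gT\cap(\gT+a)$ for general $a\in E'$. Hence $\alpha\,(D'\cdot\gamma')\leq\ell^2\gamma\gamma'=2$. This contradicts \eqref{E:alpha}, since $n\geq3$ and $m+n\geq6$.

So all components of $D$ are ample. Put $\beta=X_t\cdot\ell^{n-3}/n!$. A multiple of $\gamma\ell_{B'}^{n-3}/n!$ is represented by a general complete intersection fourfold. Its intersection with $\gT$ meets $\Sing\gT$ in finitely many double points, and the Gauss map of $\gT$ is generically finite on it. Intersecting with three general partial derivatives of $\gth$ gives
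\[
2\alpha\beta<\ell^4\gamma\,\ell_{B'}^{n-3}/n!=4.
\]
If $D=D'+D''$ then $\beta\geq D'D''D^{n-2}/n!\geq2^{n-2}$. If $D$ is irreducible then $\beta=\delta(k-1)/2k\geq\delta/4$. This is again at least $2^{n-2}$, except for the type $(1,2,\ldots,2)$, where $\beta=2^{n-3}$ and $g=2n-1\geq7$. In every case \eqref{E:alpha} gives $\alpha\beta\geq2$, a contradiction.
\end{proof}

\begin{cor}\label{C:bound}
$V^{d+1}$ is finite. For every main component $Y$ and every component $B+b$ of $V^i$ we have $\dim q(Y)\geq i-1$.
\end{cor}
\begin{proof}
Let $B\neq0$. If $m=1$ then $i\leq n-3$ and $\dim q(Y)\geq n-4$. If $m\geq2$ then $i\leq n-2$, and $\dim q(Y)\geq n-3$ by Proposition~\ref{P:stab}. In both cases $i\leq d$.
\end{proof}

\section{Free components}\label{S:free}

Corollary~\ref{C:bound} falls short of the criterion for freeness by one. Let $y$ be very general in a main component, and suppose that $\kappa_y$ vanishes on $(\tau_{<i}T)[1]$. By Lemma~\ref{L:depth}, its restriction to $(\tau_{\leq i}T)[1]$ is given by a unique map
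\[
\gamma_i:T^i\to\cH^{i-1}_{V^i}(G_y).
\]
We now determine when this map can be nonzero.

\begin{prp}\label{P:critical}
Assume that $i\leq d$ and $\gamma_i\neq0$ for the main component $Y$. Let $s$ be a very general point of an associated subvariety of the image of $\gamma_i$. Then $i=d$, the stabilizer of $Y$ is an elliptic curve $B$, and $s$ is a non-torsion point of a torsion coset $B+b$. Moreover there is a component $Y'$ of $Z$, with $q(Y')=q(Y)$ or $q(Y')=q(b-Y)$, such that $R^{d-1}p_*(S_{Y'}\ot P_b)\to\cM_d$ is nonzero.
\end{prp}
\begin{proof}
Put $e=i-1$. By Lemma~\ref{L:depth}, the associated subvariety $\Gamma$ is a component of the intersection of $Y^*+y$ with a coset, and $s=x+y$ with $(x,y)$ very general in a component of the fiber product of $Y^*$ and $Y$. Let $B+b$ be the smallest torsion coset containing $s$. It contains the image of this component. So we still have $q(Y^*)=q(b-Y)$ and $\dim q(Y)=e<d$. In particular $B\neq0$, and $e\in\{n-4,n-3\}$ by \ref{PD:supp}. Every torsion coset through $s$ contains $B+b$, so $s\notin V^j$ for $j>i$ by Corollary~\ref{C:bound}.

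Choose a complement $\tau$ of $T_s\Gamma$ in $T_xY^*$. It has dimension $e$. Let $\bar\tau\in H^e(\cO_A)$ span $\Lambda^e\tau$, and write $H^j=H^j(I_Z\ot L^2\ot P_s)$.

{\em Step 1: $\bar\tau:H^1\to H^i$ is onto.} We may assume $e\geq1$. Consider on $\BP(\tau)$ the complex of cup products with terms $H^j\ot\cO(j-i)$, $0\leq j\leq i$. By Corollary~\ref{C:bound}, $\tau$ meets the tangent space of each component of $V^j$ through $s$ in codimension at least $j-1$. By linearity, the $j$th cohomology sheaf is supported in dimension at most $e-j$ for $j\geq1$. So the $i$th hypercohomology vanishes. In the spectral sequence of the terms, the only differential which reaches $H^0(H^i\ot\cO)$ starts from $H^{e-1}(H^1\ot\cO(-e))$. It is the product with $\bar\tau$, which is therefore onto.

{\em Step 2: the choice of $Y'$.} We work near $s$, where $T=\tau_{\leq i}T$. Multiply $\gamma_i$ by a function $f$ so that its image is nonzero and killed by the ideal of $\Gamma$. Let $G_0\subset G_y$ be the subsheaf killed by the ideal of $Y^*+y$; it is free on $Y^*+y$ near $s$. Then $f\kappa_y$ is the composite
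\[
T[1]\to T^i[-e]\to G_0|_\Gamma[-e]\to G_0\to G_y,
\]
in which the third arrow is the Koszul class. Compose the first three arrows with a general linear form on the fiber of $G_0$ at $s$. The result is the linear form $\lambda\circ\bar\tau$ on $H^1$, for some nonzero linear form $\lambda$ on $H^i$. By Step 1 it is nonzero. By \ref{PD:supp} there is a $Y'$ such that
\begin{equation}\label{E:form}
H^0(S_{Y'}\ot P_s)\xrightarrow{\ \bar\tau\ }H^e(S_{Y'}\ot P_s)\to H^i\xrightarrow{\ \lambda\ }\BC
\end{equation}
is nonzero. In particular $R^ep_*(S_{Y'}\ot P_b)\to\cM_i$ is nonzero.

{\em Step 3: $Y'$ is $Y$ or $Y^*$.} Suppose not, and put $S'=S_{Y'}\ot L^{-1}\subset G$. As $y\notin Y'$, the definition of $\kappa$ shows that $S'*L\to G_y$ factors through the translate $S'_y$.

If $e=n-4$, then $Y$ is invariant under $B$, so $m=1$ and $\dim Y^*\geq d-1$. By Lemma~\ref{L:odp} we have $Z=Y^*$ near $x$. So $G_y=G_0$ and $S'_y=0$ near $s$, contradicting \eqref{E:form}.

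If $e=n-3$, then $p(Y')$ is a divisor and the general fiber $Y'_t$ has dimension $e$. By \eqref{E:form} the form $\bar\tau$ is nonzero on $Y'_t$. Let $B_2\supset B$, and let $e_2$ be the dimension of the image of $Y$ in $A/B_2$. Then $\bar\tau$ has $e-e_2$ factors pulled back from $A/B_2'$. So the general fiber of $Y'\to A/B_2'$ has dimension at most $e_2$. Consequently, if a component of the support locus of $H^j(S_{Y'})$ through $s$ is a coset of $B_2$, then $j\leq e_2$. By Lemma~\ref{L:depth},
\[
\Ext^{j-1}(\cH^j(S'*L),G_y/S'_y)=0\quad\text{near $s$, for all }j.
\]
So a map $\cH^e(S'*L)[-e]\to G_y/S'_y$ is determined by its composite with $S'*L\to\cH^e(S'*L)[-e]$. For the map induced by $f\kappa_y$ this composite is zero. But $\cH^e(S'*L)\to G_0|_\Gamma$ is nonzero by \eqref{E:form}. Moreover $G_0|_\Gamma$ injects into the $e$th local cohomology of $G_y/S'_y$, by Lemma~\ref{L:depth} and because $G_0\cap S'_y=0$. This is a contradiction.

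{\em Step 4.} Now $\dim q(Y')=e$, so Proposition~\ref{P:red}(2) excludes $e=n-3$. Hence $Y$ is invariant under $B$, $m=1$ and $i=d$.
\end{proof}

In particular, a main component with zero stabilizer is free.

\begin{prp}\label{P:neat}
Let $Y$ be a main component which is not free, with stabilizer $B$, and write $Y=B+W$ with $W\subset B'$. Then no main component is free. Moreover, if $E$ is the stabilizer of any main component, then $W$ lies in a coset of the complement of $E$.
\end{prp}
\begin{proof}
Take $Y'$ and $b$ as in Proposition~\ref{P:critical}, and put $S'=S_{Y'}\ot L^{-1}$. Either $Y'$ is a $B$-invariant main component, or it lies in a fiber of $p$. The sheaf $S_{Y'}\ot P_b$ has rank one, and it has nonzero top cohomology on the general fiber of $Y'\to p(Y')$. So the corresponding variation is constant along these fibers. Hence the pullback of $S_{Y'}\ot P_b$ to $B\times B'$ is a sum of sheaves $\cN_k\boxtimes\omega_k$. Here $\omega_k$ is the direct image of the canonical bundle of a resolution of a translate of $\pm W$, and $\cN_k$ is an ample line bundle or a skyscraper.

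Consider the composite
\[
S_{Y'}\ot P_b\to I_Z\ot L^2\ot P_b[1]\to p^*\cM_d[4].
\]
On $B\times B'$ it is $\sum\alpha_k\boxtimes\mathrm{tr}_k$, where $\mathrm{tr}_k$ is the trace and $\sum\alpha_k$ is a split surjection onto a nonzero summand of the pullback of $\cM_d$. Twist it by $L^{-1}\ot P_{a-b}$. For a suitable $B$-component of $a$, some $\alpha_k$ is nonzero on cohomology. For a general $B'$-component so is $\mathrm{tr}_k$, since it is dual to the restriction of sections. Hence
\begin{equation}\label{E:nonzero}
H^*(S'\ot P_a)\to H^{*+1}(F\ot P_a)
\end{equation}
is nonzero for $a$ in a set of dimension at least $g-1$.

Let $Y_0$ be any main component. As $\gT$ has no translations, $\dim V(Y_0)\leq g-2$. By \eqref{E:kappa} and \eqref{E:nonzero}, $\kappa_y$ is nonzero on $S'*L$ for very general $y\in Y_0$. No twist of $S_{Y'}$ has $H^d$, so $S'*L$ lives in degrees at most $d-1$. Therefore $\gamma_d$ is nonzero on the image of $\cH^{d-1}(S'*L)$, and $Y_0$ is not free.

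Let $E$ be the stabilizer of $Y_0$. By Proposition~\ref{P:critical}, $H^{d-1}(S_{Y'}\ot P_s)\neq0$ at a non-torsion point of a torsion coset of $E$, hence on the whole coset. So the $P_a$ with $a\in E$ are trivial on a resolution of $W$, which is the last claim.
\end{proof}

\section{Elliptic curves of degree two}\label{S:ell}

\begin{prp}\label{P:allfree}
If Theorem~\ref{T:main} has a counterexample, then it has one in which all main components are free.
\end{prp}

By Section~\ref{S:free} we may assume that there is a main component $Y=E+Y_2$ whose stabilizer $E$ is an elliptic curve of degree $2$. Let $B'$ be the complement of $E$. Keeping $B'$ fixed, we may vary $E$ in $A=(E\times B')/K$, and $E+Y_2$ stays in $\Sing\gT$. Being a counterexample is an open condition in this family. So we may assume that $E$ is very general, and then every other elliptic curve in $A$ lies in $B'$. Let $C=\{t_1=t_2=0\}\subset B'$ be the base scheme of the pencil $|L_{B'}|$.

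\begin{lma}\label{L:normal}
$C$ is not normal.
\end{lma}
\begin{proof}
Suppose that it is. Then it is irreducible. Define $X\subset C$ by $I_{X/C}\ot\omega_C=\pi_*\omega_{\tilde C}$, for a resolution $\pi:\tilde C\to C$. A Gorenstein surface singularity of embedding dimension $4$ is not rational, so $X$ contains $Y_2$ and has codimension $4$. It is invariant under $K$. Let $P$ be one of the three principal quotients of $B'$. We keep the same names for the images in $P$, and apply Section~\ref{S:conv} to $X\subset P$.

We claim that $X$ is tame. Up to finite sets, the $V^i$ are translates of the support loci of $\omega_{\tilde C}$. Consider a component of $V^i$ of positive dimension and of codimension $k$. By \cite{GL}, $i$ is at most the dimension $k-2$ of the general fiber of the corresponding projection of $C$. This fiber is a normal complete intersection of ample divisors, so it stays irreducible under isogenies. By \cite{K}, the $(k-2)$nd direct images of the twists of $\omega_{\tilde C}$ are then zero or flat line bundles. So $i\leq k-3$, which proves the claim.

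Thus the $Y_2+h$ are free, and $\widehat Q$ is supported on $V=V(Y_2+H)$. As $Y_2-V\subset C$, Lemma~\ref{L:chern} gives a surface $V'$ with $Y_2-V'=C$.

Let $V_1$ be a component of $V$, and let $B_0$ be the stabilizer of $Y_2-V_1$. If $B_0=0$ then $\dim V_1\leq2$ by \eqref{E:add}. Otherwise $Y_2-V_1\neq C$. Since $Y_2$ has zero stabilizer, \eqref{E:add} then shows that $V_1$ lies in a coset of $B_0$ and that the image of $Y_2$ in $P/B_0$ has codimension $3$. So $C=Y_2-V'$ does not surject onto $P/B_0$, which forces $\dim B_0=1$. Hence $\dim V\leq2$, and Proposition~\ref{P:end} applies.

If $b\neq0$, then $X\cup(X+b)\subset C$ contains an even $2$-torsion point, contradicting Lemma~\ref{L:null}(2). So $b=0$ for all three quotients. On $B'$, this says that the top cohomology of $L^2|_X$ is a line. It also says that each nonzero element of $K$, lifted to an involution of $L_{B'}$, acts trivially on this line. But the three lifts anticommute, so their product is $\pm\sqrt{-1}$, which acts on $L^2$ by $-1$.
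\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:allfree}]
By Lemma~\ref{L:normal} there is a subvariety $X\subset C$, of codimension $3$ in $B'$, along which $dt_1\wedge dt_2=0$. The two differentials do not both vanish on $X$, as $\dim\Sing\gT=d$. So a unique member $D_x$ of the pencil is singular at a general $x\in X$.

We claim that $D_x$ varies with $x$. Suppose that it is a fixed member $D$. If $D$ is one of the six members pulled back from a principal quotient $P$, then $P$ is a product or a hyperelliptic Jacobian, by \cite{EL}, \cite{MeP}, \cite{HJ}. In the first case a factor of dimension at least $2$ gives an Abelian subvariety of $A$ contradicting Lemma~\ref{L:null}(1). In the second case $X$ maps onto $\Sing\gT_P$, which contains an even $2$-torsion point, contradicting Lemma~\ref{L:null}(2).

Any other member is a branch point of $E_0\to|L_{B'}|$ for a suitable gluing $A_0=(E_0\times B')/K$. This $A_0$ is indecomposable. It is not a hyperelliptic Jacobian, since a curve of genus at least $4$ cannot be both hyperelliptic and bielliptic. Its theta divisor is singular along a translate of $X$, and by \eqref{E:sum} the Hessian there has rank at most $3$. As in Lemma~\ref{L:odp}, this translate is the zero scheme of the first Hodge ideal, so it is nondegenerate. But it lies in a coset of $B'$. This proves the claim.

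The points $u+x$, with $u\in E$ lying over $D_x$, therefore sweep out a main component $Y^\sharp$ which is not $E$-invariant and does not lie in a coset of $B'$. If $Y^\sharp$ were not free, its stabilizer would be an elliptic curve in $B'$, and Proposition~\ref{P:neat} would place $Y^\sharp$ in a coset of $B'$. So $Y^\sharp$ is free. By Proposition~\ref{P:neat} again, all main components are free.
\end{proof}

\section{Proof of the main theorem}\label{S:proof}

We take a counterexample as in Proposition~\ref{P:allfree}, and let $V$ be the intersection of the $V(Y)$ over all main components.

\begin{lma}\label{L:dimV}
$\dim V\leq3$, and the stabilizer of a $3$-dimensional component of $V$ has dimension at most $1$.
\end{lma}
\begin{proof}
Let $V_1$ be a component of dimension at least $3$. For a main component $Y$ let $B_Y$ be the stabilizer of $Y-V_1\subset\gT$. If some $B_Y$ has dimension at most $1$, both claims follow from \eqref{E:add}.

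Otherwise, for every $Y$, the image of $Y-V_1$ in $A/B_Y$ has codimension at least $3$ by Proposition~\ref{P:codim2}. The image of $Y$ has codimension at most $3$ by Proposition~\ref{P:stab}. So by \eqref{E:add}, $V_1$ lies in a coset of $B_Y$, and the general fiber of $Y\to A/B_Y$ is a divisor in a coset. The same then holds for the Abelian subvariety $B$ generated by $V_1-V_1$, and for all $Y$ at once.

A general fiber $\Delta$ of the union of the main components over $q(Y)$ is thus a reduced divisor in a coset of $B$. This coset is not contained in $\Sing\gT$, so $\gth$ or one of its first derivatives shows that $L-\Delta$ is effective on it. Hence $\omega_\Delta\ot L^{-2}$ is anti-ample. A point $b\in V^{d+1}$ would give a nonzero section of $\omega_\Delta\ot L^{-2}\ot P_{-b}$ for some such $\Delta$. So $r=0$, and Lemma~\ref{L:chern} gives $\gT=Y-V'$ with $\dim V'=3$. By \cite{Sch}, Theorem 1, summands of an ample divisor with rational singularities are geometrically nondegenerate. This contradicts $\dim q(Y)=n-3<d$.
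\end{proof}

By Proposition~\ref{P:split}(3), $Z$ is Cohen--Macaulay of pure dimension $d$. So it is the reduced union of the main components, and $V=V(Z)$.

\begin{lma}\label{L:Q}
$\widehat Q$ is supported on $V$.
\end{lma}
\begin{proof}
By Proposition~\ref{P:split}(2) it suffices to show that $\kappa$ vanishes on $(\tau_{\leq i}T)[1]$ for $i\leq d$. We use induction on $i$. Let $\Xi$ be a component of $(Z\times Z)\cap\mu^{-1}(B+b)$, where $B+b$ is a component of $V^i$. If $B=0$, its codimension in $Z\times Z$ is at least $d$. If $\Xi$ dominates a main component under one of the projections, its codimension is at least $i-1$ by Corollary~\ref{C:bound}. In the remaining case the codimension is at least $n-3\geq i-1$. Here equality would force $i=n-2$, and $Z$ would contain a $B$-invariant divisor. This is excluded by Proposition~\ref{P:red}(1).

As $Z\times Z$ is Cohen--Macaulay, the restriction of $\kappa$ to $(\tau_{\leq i}T)[1]$ is given by a map
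\[
T^i\to\mu_*\cH^{i-1}_{\mu^{-1}V^i}(G\boxtimes G).
\]
This map is determined at the generic points of those $\Xi$ which dominate a main component $Y$. Since $\sigma\kappa=-\kappa$, we may assume that they do so under the second projection. Its restriction to a very general $y\in Y$ is $\gamma_i=0$. So it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Jacobians lie in $N_{g-4}$ by \cite{AM}. It remains to rule out our counterexample.

If $r=0$, then $\widehat F$ is a sheaf in degree $d+1$ supported in dimension at most $3$. So $F*L$ lives in degrees at most $0$, and all the $V^i$ are empty. Proposition~\ref{P:gv} gives a vanishing thetanull, a contradiction.

So there is a point $b\in V^{d+1}$, and a nonzero map $\eta:L\ot L_b|_Z\to\omega_Z$. Let $Z_1$ be its support. The induced map from $\cH^{d+1}(\widehat F)$ to a translate of $L$ fails to be onto exactly on $b-V(Z_1)$. By Lemma~\ref{L:Q},
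\[
b-V\subset b-V(Z_1)\subset V,
\]
so these sets are equal. Hence the top cohomology sheaf $\cH^{d+2}(\widehat Q)\ot\widehat L$ surjects onto a twist of $\cO_V$ by $\Pic^0A$.

Suppose that $V$ has a component $V_1$ of dimension $3$, with stabilizer $B_0$. A resolution of $V_1/B_0$ has $\chi(\omega)>0$ (see \cite{EL}). So $H^3(\cO_{V_1}\ot P_a)\neq0$ for all $P_a\in\Pic^0(A/B_0)$. By Fourier inversion and Lemma~\ref{L:dimV}, the derived fiber of $Q*L=\tau_{\leq d}(F*L)$ has nonzero $H^1$ along a set of codimension at most $1$. But all the $V^i$ have codimension at least $3$ by \ref{PD:supp}. Therefore $\dim V\leq2$.

Now Proposition~\ref{P:end} applies to $Z$. If $b\neq0$, then $Z\cup(Z+b)\subset\gT$ contains an even $2$-torsion point. If $b=0$, then $A$ is a Jacobian. Both contradict the standing assumption.
\end{proof}

\end{document}
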